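\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ms}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}

\title{Lattice points in Minkowski sums beyond the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Haase, Nill, Paffenholz and Santos showed that the lattice points of
  a sum $P+Q$ of lattice polygons are sums of lattice points of $P$ and
  $Q$, as soon as the normal fan of $P$ refines that of $Q$.

  We prove this for polytopes of any dimension $n$ in three cases: if
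  all edges have length at least $n$; if $P$ is smooth and $Q$ is a
  polygon; and if $P$ and $Q$ are smooth, have the same normal fan and
  have no triangular faces. For $n=3$ triangles may be allowed, which
  settles Oda's question for two ample line bundles on a smooth toric
  threefold.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Adding two lattice polytopes is easy. Taking a lattice point of the sum
apart again is not.

For lattice polytopes $P,Q\subset\R^n$ we ask whether
\[
  \ms:(P\cap\Z^n)\times(Q\cap\Z^n)\longrightarrow(P+Q)\cap\Z^n,
  \qquad (p,q)\longmapsto p+q,
\]
is onto. If it is for all $Q=kP$, $k\ge1$, then $P$ has the
\emph{integer decomposition property} (IDP). On a toric variety, $\ms$
multiplies monomial sections of two line bundles. Oda~\cite{Oda08}
asked whether this multiplication is surjective when the variety is
smooth, one bundle is ample and the other is nef. For polytopes this
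reads as follows.

\begin{conjecture}[Oda]
  The map $\ms$ is surjective whenever $P$ is smooth and its normal fan
  refines that of $Q$.
\end{conjecture}

Smooth means that the primitive edge vectors $e_1,\dots,e_n$ at each
vertex $v$ are a lattice basis. All lengths below are lattice lengths.

Fakhruddin~\cite{Fak02} settled the case of polygons. Haase, Nill,
Paffenholz and Santos~\cite{HNPS08} showed that there smoothness is
superfluous; we call this the \emph{planar theorem}. Codenotti and
Santos~\cite{CS19} strengthened it to a statement on unimodular covers.
Smooth $3$-polytopes were recently shown to have the IDP, first by an
AI proof communicated by Micha{\l}ek, and then by Curtis and
Liu~\cite{CL26}. In arbitrary dimension there are results for
combinatorial products of simplices~\cite{Ike09,CLL26} and for
polytopes with at most $n+3$ facets~\cite{Rob24}.

Following Crespo, Pelayo and Santos~\cite{CPS23}, call a smooth
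polytope \emph{deeply smooth} if it contains the \emph{corner cube}
$v+\sum_i[0,e_i]$ at each vertex $v$.

\begin{theorem}\label{thm:smooth}
  Let $P,Q\subset\R^n$ be smooth polytopes with the same normal fan.
  Then $\ms$ is surjective in each of the following cases.
  \begin{enumerate}
  \item[(a)] $P$ and $Q$ are deeply smooth. This is automatic if no
    $2$-face of $P$ is a triangle.
  \item[(b)] $n=3$.
  \end{enumerate}
\end{theorem}

So, in every dimension, smooth polytopes without triangles have the
IDP. Part (b) extends the result of~\cite{CL26} from $Q=kP$ to any two
ample line bundles, and reproves it without the flatness theorem.

As in the plane, we can do without smoothness, if the edges are long.

\begin{theorem}\label{thm:long}
  Let $P,Q\subset\R^n$ be lattice polytopes such that the normal fan of
  $P$ refines that of $Q$. Then $\ms$ is surjective in each of the
  following cases.
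  \begin{enumerate}
  \item[(a)] All edges of $P$ and $Q$ have length at least $\dim Q$.
  \item[(b)] All edges of $P$ have length at least $n(n+1)^2/4$.
  \end{enumerate}
\end{theorem}

In particular, \emph{a lattice $n$-polytope whose edges have length at
least $n$ has the IDP}. Gubeladze~\cite{Gub12} proved this with
$4n(n+1)$ in place of $n$, and Haase and Hofmann~\cite{HH17} with
$2n(n+1)$. For pairs, the latter require each edge of $P$ to be $n$
times as long as the corresponding edge of $Q$, while our bounds do not
grow with the size of $Q$.

The bound $n$ is at most one away from the truth. For $n\ge3$ let $P=Q$
be the $(n-2)$-th dilate of $\conv(0,e_1,\dots,e_{n-1},(1,\dots,1,n))$,
where the $e_i$ are unit vectors (cf.~\cite{EW91}). Then $(1,\dots,1)$
lies in $2P$ but not in $P$, and it is not a sum of two nonzero lattice
points of the cone spanned by $P$.

Our last result contains the planar theorem as the case $n=2$. Let $P$
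be $n$-dimensional, and let $V$ be the linear space parallel to a
polygon $Q$. We say that $P$ is \emph{smooth across} $Q$ if the
following holds at each vertex of each $2$-face $F$ of $P$ parallel to
$V$: the primitive vectors of the edges not in $F$ map bijectively to a
basis of $\Z^n/(\Z^n\cap V)$. This is true if $P$ is smooth, and
vacuous if $n=2$.

\begin{theorem}\label{thm:polygon}
  Let $P\subset\R^n$ be a lattice $n$-polytope whose normal fan refines
  that of the lattice polygon $Q$. If $P$ is smooth across $Q$, then
  $\ms$ is surjective. Hence Oda's conjecture holds in every dimension
  when $\dim Q\le2$.
\end{theorem}

Some hypothesis on $P$ is needed. For $Q=\conv(0,e_1,e_2)\subset\R^3$
and $P=Q+[0,(1,1,3)]$, the point $(1,1,1)\in P+Q$ is not in the image
of $\ms$.

We do not prove the full conjecture. Our results leave open the case of
an arbitrary $Q$ in dimension three, and the case $Q=P$ for $n\ge4$ if
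$P$ is not deeply smooth. Nor can we replace $n$ by $n-1$ in the bound
on the edge lengths.

\section{Averages of boxes contain lattice points}

A \emph{$d$-box} is a parallelepiped $\sum_{i=1}^d[0,e_i]$ spanned by
linearly independent lattice vectors. Every translate of a $d$-box in
$\R^d$ contains a lattice point. The key to
Theorems~\ref{thm:smooth} and~\ref{thm:long}(a) is that this survives
averaging.

\begin{proposition}\label{prop:cover}
  Let $\Pi_1,\dots,\Pi_N\subset\R^d$ be $d$-boxes, and let
  $\lambda_k\ge0$ have sum $1$. Then every translate of
  $Z=\sum_k\lambda_k\Pi_k$ contains a point of $\Z^d$.
\end{proposition}

This is a real relative of the additive basis problem of~\cite{ALM91}.
The proof is the H\"ormander--Bombieri method of building a holomorphic
function from a singular weight. Positivity at the identity of the
torus has been used to find lattice points before, for instance
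in~\cite{AI20}.

We use H\"ormander's estimate in the following form
\cite[Corollary~5.3]{Dem12}. Let $X$ be a Stein manifold of dimension
$d$ with K\"ahler form $\omega$, and let $\varphi$ be plurisubharmonic
with $i\partial\bar\partial\varphi\ge\omega$. For every
$\bar\partial$-closed $(d,1)$-form $g$ with
$\int|g|^2e^{-2\varphi}dV_\omega<\infty$ there is a $(d,0)$-form $U$
with $\bar\partial U=g$ and $\int|U|^2e^{-2\varphi}dV_\omega<\infty$.

\begin{proof}
  Write $\Pi_k=\sum_i[0,e_{ki}]$, and fix $\theta\in\R^d$ and
  $0<\eps<1$. On $X=(\C^*)^d$ put
  \begin{multline*}
    \varphi(t)=\sum_i\theta_i\log|t_i|
    +(1-\eps)\sum_{k,i}\lambda_k\log|1-t^{e_{ki}}|\\
    +\frac{\eps d}2\log\sum_i|1-t_i|^2
    +\frac\eps2\sum_i\log(1+|t_i|^2).
  \end{multline*}
  All terms are plurisubharmonic, and the last one provides the
  K\"ahler form $\omega$. Let $\mathbf 1=(1,\dots,1)\in X$. We note
  three properties of $\varphi$.
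  \begin{enumerate}
  \item[(i)] Near $\mathbf 1$ we have
    $\varphi\le d\log\|t-\mathbf 1\|+O(1)$. So $e^{-2\varphi}$ is not
    integrable there.
  \item[(ii)] Near any other point $e^{-2\varphi}$ is integrable.
    Indeed, by the inequality of arithmetic and geometric means it is
    locally at most a constant times
    $\sum_k\lambda_k\prod_i|1-t^{e_{ki}}|^{-2(1-\eps)}$, and for each
    $k$ the monomials $t^{e_{ki}}$ are local coordinates.
  \item[(iii)] We have $\varphi(t)\le h(s)+O(1)$ on $X$, where
    $s_i=\log|t_i|$ and $h$ is the support function of
    $Z_\eps=\theta+(1-\eps)Z+\eps(d+1)[0,1]^d$. This follows from
    $\log|1-t^e|\le\log2+\max(0,\langle e,s\rangle)$.
  \end{enumerate}

  Let $\chi$ be a smooth function with compact support that equals $1$
  near $\mathbf 1$, and let $\Omega=\bigwedge_i dt_i/t_i$. By (ii) the
  estimate applies to $g=\bar\partial\chi\wedge\Omega$. It yields a
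  function $u$ with $\bar\partial u=\bar\partial\chi$ and
  $\int|u|^2e^{-2\varphi}d\mu<\infty$, where $\mu$ is Haar measure.
  Near $\mathbf 1$ the function $u$ is holomorphic, so $u(\mathbf 1)=0$
  by (i). Hence $f=\chi-u$ is a nonzero holomorphic function on $X$,
  and $\int|f|^2e^{-2h}d\mu<\infty$ by (iii).

  Expand $f=\sum_{m\in\Z^d}c_mt^m$. By Parseval's identity,
  \[
    \sum_m|c_m|^2\int_{\R^d}e^{2\langle m,s\rangle-2h(s)}\,ds<\infty .
  \]
  If $m\notin Z_\eps$, the exponent is positive on an open cone and the
  integral diverges. So $Z_\eps$ contains a lattice point. Letting
  $\eps\to0$, we find one in $\theta+Z$.
\end{proof}

This lets us test a point of $P+Q$ one direction at a time. Let $P$ be
any polytope and $Q$ a lattice polytope of dimension $d$. Call a point
\emph{good} if it can be written as $p+q$ with
\[
  p-\Pi\subseteq P\qquad\text{and}\qquad q+\Pi\subseteq Q
\]
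for some $d$-box $\Pi$.

\begin{lemma}\label{lem:good}
  Let $z\in\R^n$. Suppose that for every linear functional $w$ there is
  a good point $z'$ with $w(z')\ge w(z)$. Then $z\in P+(Q\cap\Z^n)$.
\end{lemma}

\begin{proof}
  Only finitely many boxes fit into $Q$, so the set of good points is
  compact. Hence $z$ is a convex combination $\sum\lambda_k(p_k+q_k)$
  of good points. Let $\bar p$, $\bar q$ and $Z$ be the corresponding
  combinations of the $p_k$, the $q_k$ and their boxes. Then
  $\bar p-Z\subseteq P$ and $\bar q+Z\subseteq Q$.
  Proposition~\ref{prop:cover}, applied in the affine hull of $Q$,
  gives a lattice point $q\in\bar q+Z$, and $z-q\in\bar p-Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:smooth}}

We first identify what keeps a corner cube from fitting.

\begin{lemma}\label{lem:cube}
  Suppose that the smooth polytope $P$ does not contain its corner cube
  at $v$. Then some face $E$ of $P$ is a $k$-simplex with edges of
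  length $T<k$. Moreover, of the $k+1$ facets of $P$ that cut out the
  facets of $E$, more than $T$ pass through $v$.
\end{lemma}

\begin{proof}
  Let $L$ be the ample divisor of $P$ on its toric variety. Say
  $v+\sum_{i\in I}e_i\notin P$. Let $D$ be the sum of the invariant
  prime divisors of the facets at $v$ that are transversal to the
  $e_i$, $i\in I$. If $L-D$ were nef, that point would be a vertex of
  its polytope, which lies in $P$. So $L-D$ is negative on an extremal
  ray of the Mori cone.

  By Reid's description of these rays~\cite{Rei83} (see
  also~\cite{Cas03}), the ray is spanned by a line $\gamma$ in an
  invariant $\mathbb P^k$. The $k+1$ invariant prime divisors that cut
  out the coordinate hyperplanes of $\mathbb P^k$ have degree $1$ on
  $\gamma$ and have no common point, and all others have degree at most
  $0$. Let $E$ be the face corresponding to $\mathbb P^k$. Then
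  $T=L\cdot\gamma<D\cdot\gamma\le k$, and both claims follow.
\end{proof}

In particular, a smooth polytope without triangles is deeply smooth,
and so is every smooth polygon except the unimodular triangle.

\begin{proof}[Proof of (a)]
  Let $z\in P+Q$ be a lattice point. Faces of deeply smooth polytopes
  are deeply smooth, so by induction we may assume that $P$ and $Q$ are
  $n$-dimensional and that $z$ is an interior point.

  Given $w$, choose corresponding vertices $v\in P$ and $v'\in Q$ at
  which $w$ is maximal. They have the same primitive edge vectors
  $e_i$, and $w(e_i)\le0$. As $z$ is interior, $z=v+v'+\sum t_ie_i$
  with integers $t_i\ge1$. The point $z'=(v+\sum e_i)+v'$ is good, with
  box $\sum[0,e_i]$, and $w(z')\ge w(z)$. Now apply
  Lemma~\ref{lem:good}.
\end{proof}

\begin{proof}[Proof of (b)]
  By the planar theorem we may assume $\dim P=3$. If $P$ has at most
  five facets, it is combinatorially a product of simplices, and for
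  those the conjecture is known (\cite[Corollary~4.2]{Ike09}, see
  also~\cite{CLL26}). So assume that there are at least six facets, and
  let $z\in P+Q$ be a lattice point.

  \emph{Step 1: points of height at most one.} This step follows
  \cite[Lemma~2]{CL26}. Fix a facet normal, and write $P_t$ for the
  slice of $P$ at lattice height $t$ above that facet. Height $0$ is
  the planar theorem. By smoothness, the vertices of $(P+Q)_1$ are the
  points $v+v'+e$, where $v\in P_0$ and $v'\in Q_0$ are corresponding
  vertices and $e$ is the edge vector leaving the facet. So
  $(P+Q)_1=P_0+Q_1$. Here $Q_1=\conv\{v'+e\}$ is a lattice polytope
  whose normal fan coarsens that of $P_0$. The planar theorem applies
  again, or Theorem~\ref{thm:long}(a) if $\dim Q_1\le1$.

  We may now assume that $z$ has height at least $2$ above every facet.
  As in part (a), it suffices to find for each pair $v,v'$ of
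  corresponding vertices a $3$-box $\Pi=\sum[0,f_i]$ with
  $v+\Pi\subseteq P$ and $v'+\Pi\subseteq Q$, such that all coordinates
  of $\sum f_i$ in the basis of edge vectors are at most $2$.

  \emph{Step 2: vertices of expanding triangles.} Let $E$ be a
  triangular facet of $P$ with edges of length $T$. Use the edge
  vectors at a vertex $v$ of $E$ as coordinates, with $v=0$ and
  $E\subset\{x_3=0\}$. The facets next to $E$ are given by $x_1\ge0$,
  $x_2\ge0$ and
  \[
    x_0:=T+mx_3-x_1-x_2\ge0,
  \]
  where $m\in\Z$ depends only on the fan. Call $E$ \emph{expanding} if
  $m\ge1$. If $T=1$, then $E$ is expanding. Otherwise $P$ would lie in
  the vertical prism over $E$, and would have at most six vertices and
  five facets.

  Let $E$ be expanding. The slice of $P$ at $x_3=1$ is the triangle
  $x_0,x_1,x_2\ge0$, with edges of length $T+m\ge2$. Each of the three
  edges leaving $E$ lies on a line $x_i=x_j=0$ and ends on a facet
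  \begin{equation}\label{eq:top}
    x_3\le H+\alpha x_i+\beta x_j .
  \end{equation}
  Here $H\ge1$ is the length of the edge, and the integers
  $\alpha,\beta$ depend only on the fan. If $H=1$, then
  $\alpha,\beta\ge0$ because the slice lies in $P$. They are not both
  zero, or else $P$ would be the convex hull of $E$ and the slice, with
  five facets.

  A facet that meets $\{x_3<2\}$ has a vertex with $x_3\le1$. So in the
  half-space $x_3\le2$ the polytope $P$ is defined by
  $x_0,\dots,x_3\ge0$ and the inequalities~\eqref{eq:top} with $H=1$.
  It follows that
  \begin{equation}\label{eq:two}
    (1,1,1)\in P\qquad\text{and}\qquad(1,1,2)\in P.
  \end{equation}
  Also $(1,0,2)\in P$, unless one of these inequalities reads $x_3\le1$
  on the facet $x_2=0$. In that case this facet is a trapezoid of
  height one. Then the edge leaving $E$ at $v$ has $H=1$, and the
  coefficient of $x_1$ in its inequality~\eqref{eq:top} vanishes.

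  All of this holds for $Q$ at $v'$ as well, and with $x_1$ and $x_2$
  exchanged. Suppose that each of $(1,0,2)$ and $(0,1,2)$ is missing
  from $P$ or from $Q$. Then that edge has $\alpha=\beta=0$, and $H=1$
  in one of the two polytopes, which we have excluded. So we may assume
  that $(1,0,2)$ lies in both. Then both contain the eight vertices of
  the box spanned by $(0,1,0)$, $(0,0,1)$ and $(1,0,1)$. These vectors
  add up to $(1,1,2)$, as required.

  \emph{Step 3: all other vertices.} Let $v$ lie on no expanding
  triangle. We show that $P$ contains the corner cube at $v$; the same
  argument works for $Q$. Suppose not. As $P$ is not a simplex,
  Lemma~\ref{lem:cube} gives a triangle $E$ with $T=1$ such that two of
  its neighbouring facets pass through $v$. This triangle is expanding,
  so $v$ is the far end of an edge leaving $E$.

  In the coordinates of Step 2, based at the other end of that edge, we
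  have $v=(0,0,H)$ with edge vectors $(0,0,-1)$, $(1,0,\alpha)$ and
  $(0,1,\beta)$. No facet at $v$ is a unimodular triangle, so each
  contains its corner parallelogram. Thus $(1,1,H+\alpha+\beta)\in P$,
  and the only vertex of the cube that can be missing is
  $(1,1,H+\alpha+\beta-1)$. But \eqref{eq:top} and~\eqref{eq:two} give
  $H+\alpha+\beta\ge2$. So this vertex lies between $(1,1,1)$ and
  $(1,1,H+\alpha+\beta)$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:long}}

The induction will shrink $P$, so we allow it to have arbitrary real
vertices. Write $P^u$ for the face on which the linear functional $u$
is maximal. Call the pair $(P,Q)$ \emph{$\ell$-long} if, for every $u$
and every edge of $Q^u$, the face $P^u$ contains a parallel segment of
length $\ell$. This holds if the normal fan of $P$ refines that of $Q$
and the edges of $P$ have length at least $\ell$. If $(P,Q)$ is
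$\ell$-long, then $(\alpha P^u,Q^u)$ is $\alpha\ell$-long. We refer to
$(P^u,Q^u)$ as a \emph{face pair}.

Part (a) is a special case of the following statement. Like
Gubeladze~\cite{Gub12}, we work with real translates and treat points
near the boundary by induction on faces.

\begin{theorem}\label{thm:real}
  Let $Q$ be a lattice polytope of dimension $d$ whose edges have
  length at least $d$, and let $(P,Q)$ be $d$-long. Then
  $P+Q=P+(Q\cap\Z^n)$.
\end{theorem}

In this form the constant is optimal, because a simplex
$\conv(0,\ell e_1,\dots,\ell e_d)$ with $\ell<d$ has a translate
without lattice points.

\begin{proof}
  We use induction on $d$, the case $d=0$ being trivial. Suppose that
  $z\in P+Q$ is not in $P+(Q\cap\Z^n)$. For every face pair $(F,G)$ and
  $0<\alpha<1$ we then have
  \begin{equation}\label{eq:deep}
    z\in(1-\alpha)P+\alpha F+G\quad\Longrightarrow\quad\dim G>\alpha d.
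  \end{equation}
  Indeed, if $\dim G\le\alpha d$, the induction hypothesis applies to
  $(\alpha F,G)$ and puts $z$ in $P+(G\cap\Z^n)$.

  Fix a linear functional $w$. We let $\alpha$ decrease from $1$ to
  $0$, and maintain a face pair $(F,G)$ and a point $a\in(1-\alpha)P$
  with
  \[
    z\in a+\alpha F+G .
  \]
  Start with $(P,Q)$ and $a=0$. At each stage let $b$ minimize $w$ on
  $F$, and let $\alpha'\in[0,\alpha]$ be minimal with
  \[
    z\in a+(\alpha-\alpha')b+\alpha'F+G .
  \]
  On the interval $(\alpha',\alpha)$ we say that $(F,G)$ and $b$ are
  \emph{in use}. If $\alpha'=0$ we stop. Otherwise $z$ lies on the
  relative boundary of the displayed polytope, by minimality, because
  its affine hull does not depend on $\alpha'>0$. We then replace $a$
  by $a+(\alpha-\alpha')b$ and $\alpha$ by $\alpha'$, and pass to the
  face pair of a proper face containing $z$. This lowers $\dim(F+G)$,
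  so the process ends.

  For $i=1,\dots,d$ let $(F_i,G_i)$ be the pair in use just above
  $\alpha=(i-1)/d$. Then $G_1\subseteq\dots\subseteq G_d$, and
  $\dim G_i\ge i$ by~\eqref{eq:deep}. At the end we have
  $z=\int_0^1b(\alpha)\,d\alpha+q_0$ with $q_0\in G_1$. For
  $\alpha>(i-1)/d$ the face $F$ in use contains $F_i$, so
  $w(b(\alpha))\le\min_{F_i}w$. Therefore
  \begin{equation}\label{eq:w}
    w(z)\le\frac1d\sum_{i=1}^d\min_{F_i}w+\max_{G_1}w .
  \end{equation}

  Let $v$ be a vertex of $G_1$ that maximizes $w$. Since
  $\dim G_i\ge i$, we can choose linearly independent primitive vectors
  $e_1,\dots,e_d$ such that $e_i$ points along an edge of $G_i$ at $v$.
  With $\Pi=\sum[0,e_i]$ we have
  \[
    v+\Pi\subseteq\conv(v,v+de_1,\dots,v+de_d)\subseteq Q .
  \]
  Each $F_i$ contains a segment $[p_i-de_i,\,p_i]$. So
  $p=\frac1d\sum p_i$ satisfies $p-\Pi\subseteq P$. Thus $p+v$ is good,
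  and $w(p+v)\ge w(z)$ by~\eqref{eq:w}. As $w$ was arbitrary,
  Lemma~\ref{lem:good} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}(b)]
  Let $(P,Q)$ be $\ell$-long and $z\in P+Q$. We claim that $z=p+q$,
  with $q$ in a face $G$ of $Q$ such that $p\pm\ell e/(n+1)\in P$ for
  all primitive edge vectors $e$ of $G$.

  Use induction on $\dim(P+Q)$. The centroid $c$ of $P$ satisfies
  $c-P\subseteq n(P-c)$, hence $c+(P-P)/(n+1)\subseteq P$. Let $t\ge0$
  be minimal with $z\in(1-t)c+tP+Q$. If $t=0$, take $p=c$ and $G=Q$.
  Otherwise $z$ lies in a proper face $(1-t)c+tP^u+Q^u$, and we apply
  the induction hypothesis to the $t\ell$-long pair $(tP^u,Q^u)$. This
  proves the claim.

  Now suppose that $q$ lies in a face of $G$ of dimension $j\ge1$.
  Choose $j$ independent primitive edge vectors $e_i$ of this face. Its
  affine hull contains a lattice point $q+\sum s_ie_i$ with
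  $|s_i|\le1/2$. Move towards this point until we reach it or hit a
  smaller face, and repeat. We arrive at a lattice point $q'\in G$, and
  $q-q'$ is a combination of primitive edge vectors of $G$ whose
  coefficients have absolute sum at most $n(n+1)/4$. If
  $\ell\ge n(n+1)^2/4$, then $z-q'=p+(q-q')\in P$.
\end{proof}

\section{Long chords force lattice points}

Slices of a lattice polytope are rarely lattice polygons. To handle
them we extend the planar theorem to convex sets. The three-colour
argument below is a variant of \cite[Proposition~2.1]{HNPS08}.

\begin{proposition}\label{prop:chords}
  Let $R=\bigcap_j\{\nu_j\ge c_j\}\subset\R^2$ be a lattice polygon
  with edges $f_j\subset\{\nu_j=c_j\}$, and let $S$ be a compact convex
  set that meets $R$. Suppose that, for each $j$, the set
  $S\cap\{\nu_j\ge c_j\}$ contains a segment $\sigma_j$ of length $1$
  on a lattice line parallel to $f_j$. Then $S\cap R$ contains a
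  lattice point.
\end{proposition}

\begin{proof}
  Suppose not. If $f_j$ meets $S$, then $S$ meets the line of $f_j$
  only in the relative interior of $f_j$, and we call
  $C_j=S\cap\{\nu_j<c_j\}$ a \emph{cap}. The caps cover $S\setminus R$.
  For two different caps, the convex set $S\cap\{\nu_i\le c_i\}$ meets
  $f_i$ and misses the line of $f_j$, so it lies in $\{\nu_j>c_j\}$.
  Hence each lattice point of $S$ lies in exactly one cap, its
  \emph{colour}. Each $\sigma_j$ contains a lattice point $p_j$, which
  does not have colour $j$. So at least two colours occur.

  Suppose that there are three. Choose lattice points $y_1,y_2,y_3$ of
  different colours, say $1,2,3$, whose convex hull has as few lattice
  points as possible. They are not collinear. Any further lattice point
  in their hull could replace one of them, so they span a unimodular
  triangle. Consider the open strip between the line $y_1y_2$ and its
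  parallel through $y_3$. Each of $f_1,f_2,f_3$ crosses the open
  segment $y_1y_3$ or $y_2y_3$, and so meets the strip. But the strip
  contains no vertex of $R$. Thus three edges of $R$ cross its middle
  line, which is impossible.

  So exactly two colours occur, say $1$ and $2$, with $p_1\in C_2$ and
  $p_2\in C_1$. If $f_1$ and $f_2$ are parallel, they lie between
  $\sigma_1$ and $\sigma_2$. Then $S\cap f_1$ has length at least $1$
  and contains a lattice point, a contradiction.

  Otherwise take positive multiples $x$ and $y$ of $\nu_1-c_1$ and
  $\nu_2-c_2$ as coordinates, scaled so that $(0,1)$ and $(1,0)$ are
  primitive lattice vectors. Let $A_1$ be the lower end of the vertical
  segment $\sigma_1$, and $A_2$ the left end of the horizontal segment
  $\sigma_2$. Then $y(A_1)<0\le y(A_2)$ and $x(A_2)<0\le x(A_1)$. So
  the line $A_1A_2$ has an equation
  \[
    \rho:=\lambda x+\mu y=\kappa\qquad\text{with }\lambda,\mu>0,
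  \]
  and by symmetry we may assume $\lambda\le\mu$. The segment $A_1A_2$
  meets $y=0$ in the relative interior of $f_2$. Move the origin to the
  last lattice point of $f_2$ strictly left of this intersection, and
  adjust $\kappa$. Then $0<\kappa\le\lambda$ and $a:=x(A_1)>0$. We
  still have $x(p_2)<0$, and the quadrant $x,y\ge0$ still avoids $C_1$
  and $C_2$. Since $\lambda\le\mu$, the bounded set
  \[
    \Sigma=\{\kappa\le\rho\le\kappa+\lambda,\ x\le a,\ y\le y(A_2)\}
  \]
  lies in $\conv(\sigma_1\cup\sigma_2)\subseteq S$. It remains to find
  a lattice point of $\Sigma$ in the quadrant.

  If $a\ge1$, take $(1,0)$. If $a<1$, then $p_1,p_2\in\Sigma$. Among
  the lattice points of $\Sigma$, let $p$ have $y<0$ and minimal $x$,
  and let $p'$ have $x<0$ and minimal $y$. Note that
  $\rho(p)<\lambda a<\lambda$. If $\rho(p+p')>\kappa+\lambda$, then
  $p+p'-(1,0)$ lies in $\Sigma$ and contradicts the choice of $p'$. So
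  $p+p'\in\Sigma$. This point has smaller $x$ than $p$ and smaller $y$
  than $p'$, so by minimality it lies in the quadrant.
\end{proof}

\section{Proof of Theorem~\ref{thm:polygon}}

The case $\dim Q\le1$ of the conjecture is contained in
Theorem~\ref{thm:long}(a), so let $\dim Q=2$. Let
$\pi:\R^n\to\R^n/V$ be the projection and $B=\pi(P)$, and write $P_b$
for the fibre of $P$ over $b\in B$.

Fix an edge of $Q$ with primitive vector $e$, and an integral
functional $\nu$ that restricts to its primitive outer normal on $V$.
Let $a(b)$ be the maximum of $\nu$ on $P_b$. By a \emph{chord} we mean
a set $P_b\cap\{\nu=t\}$.

\begin{lemma}\label{lem:fibre}
  For every lattice point $b\in B$, the chord at level
  $\lfloor a(b)\rfloor$ has length at least $1$.
\end{lemma}

\begin{proof}
  First, the top chord of any fibre has length at least $1$. Indeed, by
  linear programming duality it lies in a face $P^u$ with
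  $u|_V=\nu|_V$. Then $Q^u$ is our edge. By the condition on the fans,
  the projection of $P^u$ along $e$ has an edge of $P$ over each of its
  vertices. By convexity, all its fibres have length at least $1$.

  So the levels of the chords of length at least $1$ form an interval
  $[a(b)-D(b),a(b)]$. It is the image under $\nu$ of the fibre of
  $P\cap(P-e)$ over $b$. Hence $a$, $D-a$ and $D$ are concave and
  piecewise linear on $B$. We assume that $D(b)<1$ at a lattice point
  $b$, and show that $a(b)\in\Z$. This will prove the lemma.

  Choose an affine function $\phi\ge D$ on $B$ with $\phi(b)=D(b)$, and
  a vertex $c$ of $B$ that minimizes $\phi$. The fibre $P_c$ is a
  $2$-face of $P$. By hypothesis, the primitive edge vectors $\eps_i$
  of $B$ at $c$ form a lattice basis, and at each vertex of $P_c$ there
  is exactly one primitive edge vector over each $\eps_i$. It follows
  that the fibres $P_{c+\eps_i}$ are lattice polygons whose normal fans
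  coarsen that of $P_c$. It also follows that each fibre over the
  simplex $\conv(c,c+\eps_1,\dots,c+\eps_{n-2})$ is the corresponding
  Minkowski combination of $P_c$ and the $P_{c+\eps_i}$.

  Write $b=c+\sum_{i\in I}t_i\eps_i$ with integers $t_i\ge1$. Then
  $\phi(c)\le\phi(c+\eps_i)\le\phi(b)<1$ for $i\in I$. So $D<1$ for
  $P_c$ and for the $P_{c+\eps_i}$, $i\in I$. In a lattice polygon with
  $D<1$, the chord one level below the top is shorter than $1$. By
  concavity of the chord length there are only two possibilities:
  \begin{enumerate}
  \item[(1)] the top edge has length $1$ and all other chords are
    shorter, so $D=0$;
  \item[(2)] the polygon is a triangle of height one whose top edge has
    length $k\ge2$.
  \end{enumerate}

  The two types do not occur together. If some fibre has type (2), then
  $Q$ is homothetic to it. So every fibre has a left and a right edge
  parallel to the sides of this triangle, each of height at least $1$.
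  Measure slopes in multiples of $e$ per level, going down. The slopes
  of these two edges differ by $k$. In a polygon of type (1) there is a
  number $\gamma$ below all left slopes and above all right slopes.
  Comparing both sides with $\gamma$, we see that its chords would
  shrink by at least $k>1$ in total, which is absurd.

  Thus our polygons are either all of type (1), or all translates of
  one triangle. In both cases, a Minkowski combination of them in which
  $P_c$ has positive weight has the same normal fan and the same top
  length as $P_c$, and so the same value of $D$. Therefore $D$ is
  constant on an initial piece of the segment $[c,b]$. By concavity
  $D(b)\le D(c)$, while $D(b)=\phi(b)\ge\phi(c)\ge D(c)$. So $D$ is
  constant on $[c,b]$, and its concave summands $a$ and $D-a$ are
  affine there. Hence
  \[
    a(b)=a(c)+\sum_{i\in I}t_i\bigl(a(c+\eps_i)-a(c)\bigr)\in\Z .
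    \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
  Let $z\in P+Q$ be a lattice point. As in~\cite{HNPS08}, where the
  reformulation is credited to Howard, we need a lattice point in the
  intersection of $P$ with $R=z-Q$. The polygon $R$ lies over a lattice
  point $b\in B$ and meets $S=P_b$. Each edge of $Q$ gives an
  inequality $\nu\ge c_\nu$ of $R$, with $c_\nu\in\Z$. As $S$ meets
  $R$, we have $\lfloor a(b)\rfloor\ge c_\nu$. So Lemma~\ref{lem:fibre}
  supplies the segments that Proposition~\ref{prop:chords} asks for,
  and $S\cap R$ contains a lattice point.
\end{proof}

\begin{thebibliography}{HNPS08}

\bibitem[AI20]{AI20}
Florin Ambro and Atsushi Ito.
\newblock Successive minima of line bundles.
\newblock {\em Adv. Math.}, 365, 2020.

\bibitem[ALM91]{ALM91}
Noga Alon, Nathan Linial, and Roy Meshulam.
\newblock Additive bases of vector spaces over prime fields.
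\newblock {\em J. Combin. Theory Ser. A}, 57:203--210, 1991.

\bibitem[Cas03]{Cas03}
Cinzia Casagrande.
\newblock Contractible classes in toric varieties.
\newblock {\em Math. Z.}, 243:99--126, 2003.

\bibitem[CL26]{CL26}
Juliana Curtis and Gaku Liu.
\newblock Integer decomposition property of three-dimensional smooth
  polytopes: a shorter proof.
\newblock Preprint, arXiv:2610.17270, 2026.

\bibitem[CLL26]{CLL26}
Juliana Curtis, Tuong Le, and Chayim Lowen.
\newblock On smooth combinatorial products of simplices.
\newblock Preprint, arXiv:2609.25181, 2026.

\bibitem[CPS23]{CPS23}
Luis Crespo, \'Alvaro Pelayo, and Francisco Santos.
\newblock Ewald's conjecture and integer points in algebraic and
  symplectic toric geometry.
\newblock Preprint, 2023.

\bibitem[CS19]{CS19}
Giulia Codenotti and Francisco Santos.
\newblock Unimodular covers of 3-dimensional parallelepipeds and Cayley
  sums.
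\newblock Preprint, arXiv:1907.12312, 2019.

\bibitem[Dem12]{Dem12}
Jean-Pierre Demailly.
\newblock {\em Analytic Methods in Algebraic Geometry}.
\newblock International Press, 2012.

\bibitem[EW91]{EW91}
G\"unter Ewald and Uwe Wessels.
\newblock On the ampleness of invertible sheaves in complete projective
  toric varieties.
\newblock {\em Results Math.}, 19:275--278, 1991.

\bibitem[Fak02]{Fak02}
Najmuddin Fakhruddin.
\newblock Multiplication maps of linear systems on smooth projective
  toric surfaces.
\newblock Preprint, math.AG/0208178, 2002.

\bibitem[Gub12]{Gub12}
Joseph Gubeladze.
\newblock Convex normality of rational polytopes with long edges.
\newblock {\em Adv. Math.}, 230:372--389, 2012.

\bibitem[HH17]{HH17}
Christian Haase and Jan Hofmann.
\newblock Convex-normal (pairs of) polytopes.
\newblock {\em Canad. Math. Bull.}, 60:510--521, 2017.

\bibitem[HNPS08]{HNPS08}
Christian Haase, Benjamin Nill, Andreas Paffenholz, and Francisco Santos.
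\newblock Lattice points in Minkowski sums.
\newblock {\em Electron. J. Combin.}, 15, 2008. arXiv:0711.4393.

\bibitem[Ike09]{Ike09}
Atsushi Ikeda.
\newblock Subvarieties of generic hypersurfaces in a nonsingular
  projective toric variety.
\newblock {\em Math. Z.}, 263:923--937, 2009.

\bibitem[Oda08]{Oda08}
Tadao Oda.
\newblock Problems on Minkowski sums of convex lattice polytopes.
\newblock Preprint, arXiv:0812.1418, 2008.

\bibitem[Rei83]{Rei83}
Miles Reid.
\newblock Decomposition of toric morphisms.
\newblock In {\em Arithmetic and Geometry, Vol.~II}, pages 395--418.
  Birkh\"auser, 1983.

\bibitem[Rob24]{Rob24}
Sharon Robins.
\newblock Integer decomposition property of polytopes.
\newblock {\em Electron. J. Combin.}, 31(1), 2024.

\end{thebibliography}

\end{document}
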